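\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\Ss}{\mathbb S^2}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\length}{length}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\title[Large deviations of the number of nodal domains]
{On large deviations of the number of nodal domains
of random spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N(f)$ count the nodal components of a Gaussian spherical
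harmonic $f$ of degree $n$, and let $a=\lim \E N(f)/n^2$. We prove
that, for small $\e$ and large $n$, the probability that $N(f)/n^2$
differs from $a$ by more than $\e$ lies between $e^{-C\e n}$ and
$e^{-c\e n}$. This replaces the rate $\e^{15}$ of Nazarov and Sodin
by the optimal one.

We also show that the variance of $N(f)$ is at most $n^{9/4+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $\HH_n$ the space of real spherical harmonics of degree $n$
on $\Ss$, and by $\sigma$ the uniform probability measure on $\Ss$.
We give $\HH_n$ the scalar product
$\langle g,h\rangle=(2n+1)\int gh\,d\sigma$ and let $f$ be the
standard Gaussian vector in this space, so that $\E f(x)^2=1$. For
$h\in\HH_n$, let $Z(h)$ be the zero set of $h$ and $N(h)$ the number
of its connected components. Almost surely, $f$ has $N(f)+1$ nodal
domains.

Nazarov and Sodin \cite{NS1} proved that $\E N(f)/n^2$ has a limit
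$a>0$ and that
\[
\PP\big\{|N(f)/n^2-a|>\e\big\}\le C(\e)e^{-c(\e)n},
\qquad c(\e)\gtrsim\e^{15}.
\]
They showed that the dependence on $n$ is right, and asked for a
smaller power of $\e$. The question studied here is:
\textit{What is the true order of $c(\e)$}?

The method of \cite{NS1} was carried over to arithmetic random waves
by Rozenshein \cite{R}, and to plane waves and spherical caps by Priya
\cite{P}, with the powers $15$ and $16$ of $\e$ in dimension two. We
know of no earlier reduction of the power $15$.

A related question concerns the variance. The percolation model of
Bogomolny and Schmit \cite{BS} predicts that $\Var N(f)$ has order
$n^2$. The bounds recorded in \cite{NS2} are
$n^{c}\lesssim\Var N(f)\lesssim n^{4-2/15}$. For the random plane wave
in a square of side $R$, where $R$ plays the role of $n$, Beliaev,
McAuley and Muirhead \cite{BMM} obtained the upper bound $R^{7/2}$.

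Our main result says that $c(\e)$ is of order $\e$.

\begin{thm}\label{thm.main}
There are numerical constants $c,C>0$ such that, for every
$\e\in(0,a/2]$ and all $n\ge n_0(\e)$,
\[
e^{-C\e n}\le
\PP\left\{\left|\frac{N(f)}{n^2}-a\right|>\e\right\}
\le e^{-c\e n}.
\]
\end{thm}

The second result has no restriction relating $\e$ and $n$.

\begin{thm}\label{thm.var}
There are numerical constants $c,C>0$ such that, for all $n\ge2$ and
$\e>0$,
\begin{gather}
\PP\big\{|N(f)-\E N(f)|>\e n^2\big\}\le Ce^{-c\e^2n},\label{eq.unif}\\
\Var N(f)\le Cn^{9/4}\log^C (2n).\label{eq.var}
\end{gather}
\end{thm}

\begin{rem}
The lower bound in Theorem~\ref{thm.main} comes from harmonics with
too few nodal domains. We do not know whether the rate for the upper
tail alone is also of order $\e$. Our proof uses compactness and gives
no explicit $n_0(\e)$.
\end{rem}

\begin{rem}
Estimate \eqref{eq.var} falls short of the Bogomolny--Schmit
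prediction. The loss comes from Lemma~\ref{lem.long}, which bounds by
$s^{3/4+o(1)}$ the number of long nodal lines meeting a disk of $s$
wavelengths. With $s^{1/2+o(1)}$ in its place, Section~\ref{sec.var}
would give $\Var N(f)\le n^{2+o(1)}$.
\end{rem}

The proofs consist of four parts.

\smallskip\noindent{\bf I}. Long nodal lines are rare
(Section~\ref{sec.long}). If many of them were likely to run in one
direction, a small perturbation would make many of them run in a
transversal direction. There are too few almost singular zeroes for
that.

\smallskip\noindent{\bf II}. We sort the components by diameter. The
density of those of diameter about $s$ is approximated by a function
of about $s$ Gaussian coefficients (Section~\ref{sec.scales}).

\smallskip\noindent{\bf III}. We condition $f$ on a symmetric event of
probability $e^{-\eta n}$. Entropy alone shows that local statistics
move by $O(\sqrt\eta)$. We show that the conditioned local law is
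asymptotically a mixture of Gaussian laws. The terms of order
$\sqrt\eta$ then involve only the first two moments, and they cancel
by symmetry (Section~\ref{sec.cond}). The same cancellation gives
\eqref{eq.var} (Section~\ref{sec.var}).

\smallskip\noindent{\bf IV}. For the lower bound, we remove most of the
components from an equatorial band of relative width $C\e$
(Section~\ref{sec.sharp}).

\subsection*{Notation}
The letters $c$ and $C$ stand for positive numerical constants that
may change from one occurrence to the next. We write $A\lesssim B$ for
$A\le CB$, and $A\simeq B$ if $A\lesssim B\lesssim A$. We may and do
assume that $n$ is large.

\emph{We dilate the sphere to radius $n$.} The distance $d(x,y)$, the
closed disks $D(x,r)$, lengths, derivatives and the area
$dx=4\pi n^2d\sigma$ refer to the dilated sphere. We put
$d_*(x,y)=\min(d(x,y),d(x,-y))$.

By $\|\cdot\|$ we denote Hilbert space and operator norms, and by
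$\|\cdot\|_{\rm HS}$ the Hilbert--Schmidt norm. For a random variable
$\xi$ we put $\|\xi\|_p=(\E|\xi|^p)^{1/p}$ and
$\|\xi\|_{\exp}=\sup_{p\ge1}\|\xi\|_p/p$. The standard Gaussian
measure in any dimension is $\gamma$, and $\Ent\nu$ is the relative
entropy of $\nu$ with respect to $\gamma$.

\section{Main tools}

\subsection{Spherical harmonics}

The first claim collects standard facts used in \cite{NS1}. Its last
part follows from the Faber--Krahn inequality.

\begin{claim}\label{cl.basic}
Let $h\in\HH_n\setminus\{0\}$. Then

\noindent{\rm(i)}
$|h(x)|^2+|\nabla h(x)|^2+|\nabla^2h(x)|^2\lesssim\int_{D(x,1)}h^2$;

\noindent{\rm(ii)} $\length Z(h)\lesssim n^2$;

\noindent{\rm(iii)} a disk of radius $r\ge1$ contains at most $Cr^2$
components of $Z(h)$.
\end{claim}

\begin{claim}[Sogge \cite{So}]\label{cl.mass}
For $h\in\HH_n$ and $r\ge1$, we have
$\int_{D(x,r)}h^2\lesssim r\|h\|^2$.
\end{claim}

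\begin{claim}[Local length]\label{cl.length}
For $h\in\HH_n\setminus\{0\}$ and $1\le r\le n/100$,
\[
\length(Z(h)\cap D(x,r))\lesssim
r\Big(r+\log\frac{\sup_{D(x,10r)}|h|}{\sup_{D(x,r)}|h|}\Big).
\]
\end{claim}

\begin{proof}
The zero set of a harmonic function $u$ in $\mathbb R^3$ has area at
most $CR^2(1+\log(\sup_{B_{4R}}|u|/\sup_{B_R}|u|))$ in a ball $B_R$
\cite{DF,Lin}. Apply this to the homogeneous extension of $h$ and the
ball of radius $R=2r$ centered at $x$. The zero set is a cone, and
$\sup_{B_{8r}}|u|\le e^{8r}\sup_{D(x,10r)}|h|$.
\end{proof}

Let $(\theta,\varphi)$ be the co-latitude and longitude with pole $x$,
and let $P_n$ be the Legendre polynomial. The usual orthonormal basis
of $\HH_n$ consists of $e_0=P_n(\cos\theta)$, the functions
\[
e_m=\Big(2\,\frac{(n-m)!}{(n+m)!}\Big)^{1/2}
\sin^m\theta\,P_n^{(m)}(\cos\theta)\cos m\varphi,\qquad 1\le m\le n,
\]
and the functions $e_{-m}$ with $\sin m\varphi$ in place of
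$\cos m\varphi$. Let $\Pi_{x,M}$ be the orthogonal projection onto the
span of $\{e_m\colon|m|\le M\}$. It is the identity if $M\ge n$. We
drop an index that is fixed.

\begin{claim}[Truncation]\label{cl.tail}
There is a large integer $C_0$ such that, for $r\ge1$ and $M\ge C_0r$,
\[
\|h-\Pi_{x,M}h\|_{C^1(D(x,r))}\le
\sum_{|m|>M}e^{-10|m|}|\langle h,e_m\rangle|.
\]
\end{claim}

\begin{proof}
On $[-1,1]$ we have
$|P_n^{(m)}|\le P_n^{(m)}(1)=\frac{(n+m)!}{2^mm!(n-m)!}$. Hence
$|e_m|\le\sqrt2\,(r+1)^{|m|}/|m|!$ on $D(x,r+1)$. Now use
Claim~\ref{cl.basic}(i).
\end{proof}

\begin{claim}\label{cl.proj}
For $1\le M\le n$,

\noindent{\rm(i)} $\int\Pi_{x,M}\,d\sigma(x)=\frac{2M+1}{2n+1}I$;

\noindent{\rm(ii)} $\|\Pi_{x,M}h\|^2\lesssim M^{-1}\int_{D(x,CM)}h^2$;

\noindent{\rm(iii)}
$\|\Pi_{x,M}\Pi_{y,M}\|^2\lesssim\min(1,M^2/d_*(x,y))$.
\end{claim}

\begin{proof}
Part (i) is Schur's lemma.

The $e_m$ are orthogonal on every disk centered at $x$. So for (ii) we
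need $\int_{D(x,CM)}e_m^2\gtrsim M$ when $|m|\le M$. The integral over
the whole sphere is $\simeq n$, which settles the case $M\ge cn$. Let
$M\le cn$ with small $c$. The $\theta$-dependent factor of $e_m$,
multiplied by $\sqrt{\sin\theta}$, solves
\[
y''+Qy=0,\qquad Q=(n+\tfrac12)^2-(m^2-\tfrac14)/\sin^2\theta .
\]
On $[4M/n,\pi/2]$ the function $Q$ is monotone and $Q\simeq n^2$.
Since $(y'^2+Qy^2)'=Q'y^2$, the quantity $y'^2+Qy^2$ varies there by a
bounded factor. Therefore the averages of $y^2$ over subintervals of
length at least $1/n$ are comparable. By Claim~\ref{cl.mass}, the cap
$\theta\le4M/n$ carries at most half of the integral of $e_m^2$ over
the hemisphere. Hence the ring $4M/n\le\theta\le5M/n$ contributes
$\simeq M$.

By (ii), applied at both points,
\[
\|\Pi_x\Pi_y\|^2\le\tr(\Pi_x\Pi_y)\lesssim
M^{-2}\int_{D(x,CM)}\int_{D(y,CM)}K(z,z')^2\,dz'\,dz,
\]
where $K(z,z')=P_n(\cos(d(z,z')/n))$ is the reproducing kernel.
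Bernstein's inequality \cite[Theorem~7.3.3]{Sz} gives
$K^2\lesssim1/d_*$. This proves (iii) when $d_*(x,y)$ exceeds a large
multiple of $M$. Otherwise (iii) is trivial.
\end{proof}

\subsection{Probabilistic claims}

We use the following classical facts.

\smallskip\noindent\emph{Isoperimetry.} If $\gamma(A)\ge e^{-T}$ and
$T\ge1$, then the $C\sqrt T$-neighbourhood of $A$ has measure at least
$9/10$.

\smallskip\noindent\emph{Hypercontractivity} \cite{J}. Let $U_\lambda$
be the Ornstein--Uhlenbeck operator, which multiplies the $k$-th
Wiener chaos by $\lambda^k$. Then $\|U_\lambda g\|_q\le\|g\|_p$ if
$1<p\le q$ and $\lambda^2\le\frac{p-1}{q-1}$. In particular,
$\|g\|_{\exp}\lesssim\|g\|_2$ for polynomials of degree at most $2$.

\smallskip\noindent\emph{The entropy inequality.} For a probability
measure $\nu$,
\begin{equation}\label{eq.ent}
\int g\,d\nu\le\Ent\nu+\log\int e^g\,d\gamma .
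\end{equation}
Hence $\int|g|\,d\nu\lesssim\|g\|_{\exp}(1+\Ent\nu)$, the norm being
taken with respect to $\gamma$.

\begin{claim}[Subadditivity of entropy]\label{cl.BL}
For a probability measure $\nu$ on $\HH_n$, its images under the
projections satisfy
\[
\int\Ent(\Pi_{x,M}\nu)\,d\sigma(x)\le\frac{2M+1}{2n+1}\Ent\nu .
\]
\end{claim}

This is the entropy form of the geometric Brascamp--Lieb inequality
\cite{CC}. Indeed, Claim~\ref{cl.proj}(i) and Jensen's inequality give
the same bound for the relative Fisher information, and one integrates
it along the Ornstein--Uhlenbeck flow.

Adapting a notion from \cite{NS1}, we call $h$
\emph{$\beta$-unstable} on a set if $|h|\le\beta$ and
$|\nabla h|^2\le\beta$ at some point of that set.

\begin{claim}\label{cl.local}
For $T\ge1$ and $0<\beta\le1$,

\noindent{\rm(i)} $\PP\{\|f\|_{C^2(D(x,1))}>T\}\lesssim e^{-cT^2}$;

\noindent{\rm(ii)} $\PP\{\length(Z(f)\cap D(x,3))>T\}\lesssim e^{-cT}$;

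\noindent{\rm(iii)}
$\PP\{f\text{ is $\beta$-unstable on }D(x,1)\}
\lesssim\beta\log^2(2/\beta)$.
\end{claim}

\begin{proof}
Part (i) follows from Claim~\ref{cl.basic}(i), since
$\|f(y)^2\|_{\exp}\lesssim1$. Part (ii) follows from (i),
Claim~\ref{cl.length} and the bound $\PP\{|f(x)|<t\}\le t$.

In (iii), put $B=C\sqrt{\log(2/\beta)}$. Discarding an event of
probability $C\beta$, we have $\|f\|_{C^2(D(x,2))}\le B$. Instability
then forces $|f|\le3B\beta$ and $|\nabla f|\le2B\sqrt\beta$ on a disk
of radius $\sqrt\beta$. Since $f(y)$ and $\nabla f(y)$ are independent
and non-degenerate, the part of $D(x,2)$ where these two inequalities
hold has mean area at most $CB^3\beta^2$. Apply Markov's inequality.
\end{proof}

\section{Long nodal lines}\label{sec.long}

Fix a point $x_0$. Let $k(s)$ be the number of components of $Z(f)$ of
diameter at least $s$ that meet $D(x_0,s)$. Length estimates, as used
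in \cite{NS1,P}, bound $k(s)$ by about $s$. We need to gain a power.
From now on, $c_0$ is a sufficiently small numerical constant.

\begin{lemma}\label{lem.long}
For $1\le s\le c_0n$ and $p\ge1$, we have
$\|k(s)\|_p\lesssim s^{3/4}(p+\log s)^C$.
\end{lemma}

\subsection{A harmonic cannot concentrate on the unstable disks}

Fix a point $x$ and a large $w\le n/100$. Put $L=\log w$, and write
$A\preceq B$ if $A\le L^CB$. Let $\{x_j\}$ be a maximal $1$-separated
subset of $D(x,10w)$, and let $D_j=D(x_j,1)$. Let $J_\beta$ be the set
of those $j$ for which $f$ is $\beta$-unstable on $D_j$.

\begin{claim}\label{cl.good}
With probability at least $1/2$, we have $\|f\|_{C^2(D(x,11w))}\le L$
and, for every dyadic $\beta\in[w^{-1/2},1]$ and every $h\in\HH_n$,
\[
\#J_\beta\preceq\beta w^2,\qquad
\sum_{j\in J_\beta}\sup_{D(x_j,2)}h^2\preceq\beta w\|h\|^2 .
\]
\end{claim}

\begin{proof}
The bounds on $\|f\|_{C^2}$ and $\#J_\beta$ hold with probability
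close to $1$ by Claim~\ref{cl.local}. For the last bound, let
$\Pi_j=\Pi_{x_j,\lceil L\rceil}$, and let $\chi_j$ be the indicator of
the event that $\Pi_jf$ is $4\beta$-unstable on $D_j$. By
Claim~\ref{cl.tail}, outside an event of probability $1/w$ we have
$\|f-\Pi_jf\|_{C^1(D_j)}\le1/w$ for all $j$. Then
$J_\beta\subset\{j\colon\chi_j=1\}\subset J_{9\beta}$. In particular,
$\E\chi_j\preceq\beta$. Also,
$\sup_{D(x_j,2)}|h|\le\|\Pi_jh\|+w^{-9}\|h\|$. Since there are at most
$L$ values of $\beta$, it suffices to prove that
$\E\|\sum\chi_j\Pi_j\|\preceq\beta w$.

Claims~\ref{cl.proj}(ii) and \ref{cl.mass} give
$\|\sum\Pi_j\|\preceq w$. So we may replace $\chi_j$ by
$\bar\chi_j=\chi_j-\E\chi_j$. Split the points $x_j$ into at most
$L^C$ classes, each $L^6$-separated. It is enough to show that, for
each class,
\begin{equation}\label{eq.trace}
\E\tr\Big(\sum\bar\chi_j\Pi_j\Big)^4
=\sum_{j_1,\dots,j_4}\E(\bar\chi_{j_1}\cdots\bar\chi_{j_4})
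\tr(\Pi_{j_1}\cdots\Pi_{j_4})\preceq(\beta w)^4 .
\end{equation}
Put $\kappa_{ij}=(1+d(x_i,x_j))^{-1/2}$. By Claim~\ref{cl.proj}(iii),
$\|\Pi_i\Pi_j\|\lesssim L\kappa_{ij}$, and therefore
\[
|\tr(\Pi_{j_1}\cdots\Pi_{j_4})|\preceq
\kappa_{j_1j_2}\kappa_{j_2j_3}\kappa_{j_3j_4}\kappa_{j_4j_1}.
\]

Let $\mathcal I$ be the set $\{j_1,\dots,j_4\}$. For $i\in\mathcal I$,
let $g_i$ be $\bar\chi_i$ raised to the multiplicity of $i$, viewed as
a function of $\Pi_if$. Put
$\rho_i=\sum_{j\in\mathcal I\setminus\{i\}}\|\Pi_i\Pi_j\|\le1/(3L)$.
The joint covariance of the vectors $\Pi_if$ remains non-negative
after we subtract $(1-\rho_i)I$ from its diagonal blocks. So, in
distribution,
$\Pi_if=\sqrt{\rho_i}\,Y_i+\sqrt{1-\rho_i}\,Z_i$, where each $Y_i$ and
$Z_i$ is a standard Gaussian vector, and the $Z_i$ are independent of
each other and of the $Y$'s. Averaging over the $Z_i$, and then using
H\"older's inequality and hypercontractivity, we get
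\[
\Big|\E\prod g_i\Big|\le\prod\|U_{\sqrt{\rho_i}}\,g_i\|_4
\le\prod\|U_{\sqrt{3L\rho_i}}\,U_{1/\sqrt L}\,g_i\|_2 .
\]
Here $\|U_{1/\sqrt L}\,g_i\|_2\le\|g_i\|_{1+1/L}\preceq\beta$. If $i$
has multiplicity one, then $g_i$ is even and centered, and
$U_{\sqrt{3L\rho_i}}$ gains the further factor
$3L\rho_i\preceq\sum_{j\in\mathcal I\setminus\{i\}}\kappa_{ij}$.

Thus each term of \eqref{eq.trace} is $\preceq\beta^{|\mathcal I|}$
times a sum of boundedly many products of $\kappa_{ij}$ over the edges
of a loopless multigraph on $\mathcal I$. Dropping factors if
necessary, we keep $0,2,5,8$ edges for $|\mathcal I|=1,2,3,4$
respectively. These edges split into four forests: two for the edges
coming from the trace, and two for those coming from the $\rho_i$. The
average of $\kappa_{ij}^4$ over all $j$ is $\preceq w^{-2}$. So, by
H\"older's inequality, every edge gains a factor $w^{-1/2}$ when we
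average over the indices. The left-hand side of \eqref{eq.trace} is
therefore
\[
\preceq\beta w^2+\beta^2w^3+\beta^3w^{7/2}+\beta^4w^4
\lesssim(\beta w)^4,
\]
because $\beta\ge w^{-1/2}$.
\end{proof}

\subsection{Gates}

A \emph{gate} of size $w$ is a point $x$ with two unit tangent vectors
$u,v$ at $x$ such that $|u\cdot v|\le4/5$. Let $y$ be normal
coordinates at $x$. An arc \emph{passes} the gate if it lies in
$\{|y|\le10w,\ |y\cdot u|\le w\}$ and meets both sets
$\{\pm y\cdot v\ge1.1w\}$. Let $k_G(h)$ be the largest number of
non-overlapping arcs of $Z(h)$ that pass the gate $G$.

\begin{claim}\label{cl.gate}
If $G$ has size $w\in[1/3,n/100]$, then
$\|k_G(f)\|_p\lesssim w^{3/4}(p+\log(2+w))^C$.
\end{claim}

\begin{proof}
For bounded $w$ this follows from Claim~\ref{cl.local}(ii), so let $w$
be large. Given $T\ge1$ and an integer $k$, let $\mathcal A$ be the
set of harmonics with $k_G\ge k$ whose nodal length is at most $T$ in
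every disk of radius $3$ centered in $D(x,10w)$. Let $\mathcal A'$ be
its image under the reflection that fixes $x$ and swaps $u$ and $v$.

Suppose that $\gamma(\mathcal A)=\gamma(\mathcal A')\ge e^{-T}$. By
isoperimetry, there is a harmonic $f$ satisfying the conclusions of
Claim~\ref{cl.good} such that
\[
f+h\in\mathcal A,\qquad f+h'\in\mathcal A',\qquad
\|h\|^2+\|h'\|^2\lesssim T .
\]
Take one of the $k$ arcs $\Gamma\subset Z(f+h)$ and one of the $k$
arcs $\Gamma'\subset Z(f+h')$. Move each $y\in\Gamma$ to
$y'=\exp_y(\nabla f(y)/L)$. Then $d(y,y')\le1$ and, by Taylor's
formula,
\[
f(y')-f(y)\ge|\nabla f(y)|^2/(2L).
\]
The moved curve and $\Gamma'$ cross the rhombus
$\{|y\cdot u|,|y\cdot v|\le1.05w\}$ between different pairs of
opposite sides. Hence $y'\in\Gamma'$ for some $y\in\Gamma$. Let
$y\in D_j$, and put $H_j=\sup_{D(x_j,2)}(|h|+|h'|)$. Since
$f(y)=-h(y)$ and $f(y')=-h'(y')$, we find that $f$ is $4LH_j$-unstable
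on $D_j$. Call an index $j$ with this property \emph{active}. At most
$T$ arcs of either family meet $D(x_j,2)$. So there are at least
$k^2/T^2$ active indices.

We now count them from above. For the least dyadic
$\beta\ge w^{-1/2}$, we have $\#J_\beta\preceq w^{3/2}$. An active
$j\in J_{2\beta}\setminus J_\beta$ has $4LH_j>\beta$. So the number of
such $j$ is
\[
\preceq\beta^{-2}\sum_{j\in J_{2\beta}}H_j^2\preceq Tw/\beta
\le Tw^{3/2}.
\]
Likewise, the number of active $j\notin J_1$ is
$\preceq\sum H_j^2\lesssim Tw$, by Claims~\ref{cl.basic}(i) and
\ref{cl.mass}. Altogether, $k^2\preceq T^3w^{3/2}$.

For larger $k$ we must have $\gamma(\mathcal A)<e^{-T}$. Together with
Claim~\ref{cl.local}(ii), this gives
$\PP\{k_G(f)>L^CT^{3/2}w^{3/4}\}\lesssim w^2e^{-cT}$ for all $T\ge1$.
The moment bound follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem.long}}

A long curve need not pass a gate of comparable size, so we cut it
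into pieces. We work in normal coordinates at $x_0$ with the Euclidean
metric. Almost surely $Z(f)$ is smooth. Each component counted by
$k(s)$ contains an arc of diameter at least $s/2$ lying in
$D(x_0,2s)$.

Call an arc of diameter $\Delta$ \emph{flat} if it lies in a strip of
width $\frac34\Delta$. Split a non-flat arc into two subarcs of equal
diameter $\Delta'$, and project them onto a unit vector. The
difference between the midpoints of the two projections is an odd
continuous function of that vector, so it vanishes somewhere. Hence
the whole arc lies in a strip of width $\Delta'$, and
$\Delta'>\frac34\Delta$. Thus splitting increases the sum of squared
diameters, and it increases the sum of diameters by at least
$\Delta/2$.

Keep splitting non-flat arcs of diameter at least $1$. The process
stops because the length is finite. Each final arc is flat or has
diameter in $[\frac12,1)$. Let $n_r$ be the total number of final arcs
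with diameter in $[r,2r)$. Then
\begin{equation}\label{eq.split}
s^2k(s)\lesssim\length(Z(f)\cap D(x_0,2s))
+\sum_{r=1,2,4,\dots;\ r\le4s}r^2n_r .
\end{equation}

For a flat arc of diameter $\Delta$, let $u$ be the normal to its
strip, and $v$ the direction of a segment realizing its diameter. Then
$|u\cdot v|\le3/4$. Let $x$ be the point where the perpendicular
bisector of this segment meets the midline of the strip, and let
$w=0.42\Delta$. Taking $x$ as the origin, we see that all the
inequalities that define a gate and passing it hold with a fixed
relative margin. They survive a small change of $x,u,v,w$. They also
survive the passage to normal coordinates at $x$, which distorts by
$O(c_0^2)$. So each arc counted by $n_r$ passes a gate from a
non-random family of at most $C(s/r)^2$ gates of size $\simeq r$.

Take $L^p$ norms in \eqref{eq.split}. The first term contributes at
most $Cps^2$ by Claim~\ref{cl.local}(ii). The others are bounded by
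Claim~\ref{cl.gate}. \hfill$\Box$

\section{Splitting $N(f)$ into scales}\label{sec.scales}

For $s=1,2,4,\dots$, let $\omega_s$ be the piecewise linear function
on $[0,\infty)$ that equals $1$ at $2s$, vanishes at the other nodes
$2,4,8,\dots$, and is constant on $[0,2]$. Then $\sum\omega_s=1$. Put
\[
\phi_s(h,x)=\sum_\Gamma\omega_s(\diam\Gamma)\,
\frac{(s-d(x,\Gamma))_+}{\int(s-d(y,\Gamma))_+\,dy},\qquad
N_s(h)=\int\phi_s(h,x)\,dx,
\]
where $\Gamma$ runs over the components of $Z(h)$. Each term is at
most $Cs^{-2}$, vanishes unless $\Gamma\subset D(x,5s)$, and is
$Cs^{-3}$-Lipschitz in $\Gamma$ for the Hausdorff distance. By
Claim~\ref{cl.basic},
\begin{equation}\label{eq.scales}
N=\sum_sN_s,\qquad\sum_{s>S}N_s\lesssim\frac{n^2}S,\qquad
0\le\phi_s\lesssim1 .
\end{equation}
Since $\omega_s$ is supported in $[s,4s]$ for $s\ge2$,
Lemma~\ref{lem.long} gives
\begin{equation}\label{eq.phi}
\|\phi_s(f,x)\|_p\lesssim s^{-5/4}(p+\log s)^C,\qquad s\le c_0n .
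\end{equation}
For the rest of this section we fix $x$ and $s\le c_0n$.

\begin{claim}[Stability]\label{cl.stab}
Let $\delta\le1/4$. If $h$ is not $4\delta$-unstable on $D(x,6s)$ and
$\|g-h\|_{C^1(D(x,6s))}\le\delta$, then
$|\phi_s(g,x)-\phi_s(h,x)|\lesssim\sqrt\delta$.
\end{claim}

\begin{proof}
Let $h_t=h+t(g-h)$, $0\le t\le1$. At the zeroes of $h_t$ in $D(x,6s)$
we have $|\nabla h_t|\ge\sqrt\delta$. So there the zero set moves by
an isotopy with normal speed at most $\sqrt\delta$. This pairs each
component that contributes to either sum with a component of the other
zero set at Hausdorff distance at most $\sqrt\delta$. There are at
most $Cs^2$ pairs.
\end{proof}

Let $F$ be either $\phi_s(\cdot,x)$ or $-\phi_s(\cdot,x)$, and write
$|h|_s=\|h\|_{C^1(D(x,20s))}$. For $M\ge M_s=20C_0s$, define
\begin{align*}
\psi_M(h)&=\sup_{g\in\HH_n}\big\{F(g)-e^M|g-\Pi_Mh|_s\big\},\\
\tau_M(h)&=\sum_{|m|>M}e^{-9|m|}|\langle h,e_m\rangle| .
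\end{align*}
Note that $\|\tau_M(f)\|_{\exp}\lesssim e^{-9M}$.

\begin{claim}\label{cl.psi}
{\rm(i)} $\psi_M$ is an even function of $\Pi_Mh$, bounded by $C$ in
absolute value, with Lipschitz constant at most $Ce^M$;

\noindent{\rm(ii)} $F\le\psi_M+\tau_M$ and
$\psi_{2M}\le\psi_M+\tau_M$;

\noindent{\rm(iii)} $\|\psi_M(f)-F(f)\|_2\lesssim e^{-M/3}$;

\noindent{\rm(iv)} $\|\psi_{M_s}(f)\|_{\exp}\lesssim s^{-1-c}$.
\end{claim}

\begin{proof}
Part (i) holds because $F$ is even and bounded and
$|h|_s\lesssim\|h\|$. Part (ii) follows from Claim~\ref{cl.tail} and
the triangle inequality.

Only those $g$ with $|g-\Pi_Mf|_s\le Ce^{-M}$ matter in the supremum.
Outside an event of probability $C\exp(-ce^M)$ we have
$\tau_M(f)\le1$, and then all such $g$ satisfy
\begin{equation}\label{eq.near}
|g-f|_s\le Ce^{-M}.
\end{equation}
By Claims~\ref{cl.stab} and \ref{cl.local}(iii), we get
$|\psi_M(f)-F(f)|\lesssim e^{-M/2}$ outside an event of probability
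$CM^4e^{-M}$. This proves (iii).

In (iv), $M=M_s$ and we may assume that $s$ is large. Combine the
estimate just obtained with \eqref{eq.phi} for $p=s^\alpha$, where
$\alpha\in(0,1/8)$ is a small constant. We get
$|\psi_M(f)|\lesssim s^{-9/8}$ outside an event of probability
$C\exp(-s^\alpha)$.

We also need a cruder bound with a smaller exceptional event. Take
$\lfloor s^{1/4}\rfloor$ points spaced $s^{3/4}$ apart along a radius
of $D(x,2s)$. The values of $f$ at these points have correlations
$O(s^{-3/8})$, so their covariance matrix is at least $\frac12I$.
Hence, outside an event of probability $C\exp(-cs^{5/4})$,
\[
\sup_{D(x,2s)}|f|\ge e^{-s},\qquad\sup_{D(x,20s)}|f|\le e^s,\qquad
\tau_M(f)\le1 .
\]
By Claim~\ref{cl.length}, every $g$ satisfying \eqref{eq.near} then has
nodal length at most $Cs^2$ in $D(x,2s)$. A component that contributes
to $\phi_s(g,x)$ uses at least $s$ of this length. So
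$\phi_s(g,x)\lesssim1/s$ for all such $g$, and
$|\psi_M(f)|\lesssim1/s$. Altogether,
\[
\|\psi_M(f)\|_p\lesssim
s^{-9/8}+s^{-1}e^{-s^\alpha/p}+e^{-cs^{5/4}/p}
\lesssim p\,s^{-1-\alpha}.\qedhere
\]
\end{proof}

\section{Conditioning on a rare event}\label{sec.cond}

\subsection{Main lemma}

Call a set $A\subset\HH_n$ of positive measure \emph{symmetric} if it
is invariant under rotations and under multiplication by non-zero real
numbers. Conditioning on $A$ does not change the law of $\|f\|$. So,
by Schur's lemma,
\begin{equation}\label{eq.moments}
\E[f\mid A]=0,\qquad\E[f\otimes f\mid A]=I .
\end{equation}
For a function $\psi$, put
\[
\Delta_A(\psi)=\E[\psi(f)\mid A]-\E\psi(f),\qquad
b(\psi)=\|\psi(f)\|_2+\|\psi(f)_+\|_{\exp}.
\]

\begin{lemma}\label{lem.main}
Fix $\eta,b>0$ and $M\ge1$, and let $n\to\infty$ along some sequence.
Let $A_n$ be symmetric sets with $\gamma(A_n)\ge e^{-\eta n}$. Let
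$\psi_n$ be even functions of $\Pi_{x,M}h$ that are uniformly bounded,
uniformly Lipschitz, and satisfy $b(\psi_n)\le b$. Then
\[
\limsup\Delta_{A_n}(\psi_n)\le CMb\,\eta .
\]
\end{lemma}

We first derive the concentration estimates. Fix $s$ and the sign of
$F$. Put $\Psi_0=\psi_{M_s}$ and
$\Psi_j=\psi_{2^jM_s}-\psi_{2^{j-1}M_s}$ for $j\ge1$. By
Claim~\ref{cl.psi} and \eqref{eq.moments}, for every $J$,
\begin{equation}\label{eq.chain}
\Delta_A(F)\le\sum_{j=0}^J\Delta_A(\Psi_j)+Ce^{-2^JM_s/3}.
\end{equation}
The same claim gives $b(\Psi_j)\le b_j$, where $b_0=Cs^{-1-c}$ and
$b_j=C\exp(-c2^js)$ for $j\ge1$. Hence
\begin{equation}\label{eq.sum}
\sum_{j\ge0}2^jM_s\,b_j\lesssim s^{-c}.
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm.main}]
Let $A_n$ be as in the lemma. Apply the lemma to each $\Psi_j$ in
\eqref{eq.chain}, and then let $J\to\infty$. Using both signs of $F$,
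we get $\limsup|\Delta_{A_n}(\phi_s(\cdot,x))|\lesssim\eta s^{-c}$. By
rotation invariance,
$\Delta_{A_n}(N_s)=4\pi n^2\Delta_{A_n}(\phi_s(\cdot,x))$. Sum over
dyadic $s\le S$, use \eqref{eq.scales}, and let $S\to\infty$. This
gives
\[
\limsup|\Delta_{A_n}(N)|/n^2\le C_1\eta
\]
with a numerical constant $C_1$. Take $\eta=\e/(2C_1)$. If either of
the events $\{\pm(N/n^2-a)>\e\}$ had probability at least
$e^{-\eta n}$ for infinitely many $n$, we would get $\e\le\e/2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq.unif}]
Let $A$ be symmetric with $\gamma(A)=e^{-\eta n}$, and let $\psi$ be a
function of $\Pi_{x,M}h$ with $b(\psi)\le b$. By Claim~\ref{cl.BL},
the conditional law of $\Pi_{x,M}f$ has entropy at most $CM\eta$. From
$e^y\le1+y+y^2e^{y_+}$ we get
$\log\E e^{\lambda(\psi-\E\psi)}\lesssim\lambda^2b^2$ for
$0\le\lambda\le c/b$. So \eqref{eq.ent} yields
$\Delta_A(\psi)\lesssim Mb(\sqrt\eta+\eta)$. Using this in
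\eqref{eq.chain} for all $s\le c_0n$, together with \eqref{eq.sum} and
\eqref{eq.scales}, we obtain
\[
|\Delta_A(N)|/n^2\lesssim\sqrt\eta+\eta+1/n .
\]
Take $A=\{\pm(N-\E N)>\e n^2\}$. Only the range
$n^{-1/2}\le\e\lesssim1$ needs proof, and there we get
$\eta\gtrsim\e^2$.
\end{proof}

The rest of this section proves Lemma~\ref{lem.main}.

\subsection{Gaussian measures of small entropy}

\begin{claim}\label{cl.gauss}
Let $\psi$ be a bounded even function on $\mathbb R^k$ with
$b(\psi)\le b$. Let $q$ be its projection in $L^2(\gamma)$ onto the
polynomials of degree at most $2$. There is a numerical constant $C_2$
such that every probability measure $\nu$ of finite entropy satisfies
\[
\int(\psi-q)\,d\nu\le C_2b\,(1+\Ent\nu),
\]
and every Gaussian measure $\nu$ satisfies
$\int(\psi-q)\,d\nu\le C_2b\Ent\nu$.
\end{claim}

\begin{proof}
The first bound follows from $\psi-q\le\psi_+ +|q|$ and
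\eqref{eq.ent}. It implies the second one unless $\Ent\nu$ is small.

Let $\nu$ be Gaussian with mean $v$, covariance $I+B$ and small
positive entropy. Since $2\Ent\nu=\|v\|^2+\tr(B-\log(I+B))$, we have
$\|v\|^2+\|B\|_{\rm HS}^2\lesssim\Ent\nu$. Choose $\lambda\le1$ with
$\lambda^4=C\Ent\nu$, so that $\tilde B=B/\lambda^2$ has
$\|\tilde B\|_{\rm HS}\le1/2$ and $\tilde v=v/\lambda$ has
$\|\tilde v\|\le1$. Let $\varrho$ be the density with respect to
$\gamma$ of the Gaussian measure with mean $\tilde v$ and covariance
$I+\tilde B$. Then $d\nu/d\gamma=U_\lambda\varrho$, and
\[
\|\varrho\|_2^2=\det(I-\tilde B^2)^{-1/2}
\exp\langle(I-\tilde B)^{-1}\tilde v,\tilde v\rangle\lesssim1 .
\]
Since $\psi$ is even, $\psi-q$ has only chaoses of order at least $4$.
Hence
$\int(\psi-q)\,d\nu\le\lambda^4\|\psi\|_2\|\varrho\|_2
\lesssim b\Ent\nu$.
\end{proof}

\subsection{A weak observation makes the local law Gaussian}

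We keep the assumptions of Lemma~\ref{lem.main} and put $d=2n+1$. Let
$X$ have the law $\mu=\gamma(\,\cdot\mid A_n)$, let $Z$ be an
independent standard Gaussian vector in $\HH_n$, and let
\[
Y=tX+\sqrt t\,Z .
\]
The law of $X$ given $Y=y$ is the measure $\mu_y$ proportional to
$e^{\langle y,\xi\rangle-t\|\xi\|^2/2}\,d\mu(\xi)$. Denote its mean by
$m(y)$, so that $\nabla m(y)=\Cov(\mu_y)$.

This is Eldan's stochastic localization \cite{E}, in the form
described in \cite{EM}. If we replace $\sqrt t\,Z$ by a Brownian
motion, then $m(Y)$ becomes a martingale in $t$ with diffusion matrix
$\Cov(\mu_Y)$. Hence
$\int_0^\infty\E\|\Cov(\mu_Y)\|_{\rm HS}^2\,dt\le\E\|X\|^2=d$. We fix
$t=t_n\in[\eta,2\eta]$ such that
\begin{equation}\label{eq.cov}
t\,\E\|\Cov(\mu_Y)\|_{\rm HS}^2\le2d .
\end{equation}
Let $\nu_n=\Pi_{x,M}\mu_Y$. It is a random probability measure on
$\mathbb R^{2M+1}$.

The mutual information of $X$ and $Y$ is at most
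$\frac d2\log(1+t)\le\eta d$. Therefore
$\E\Ent\mu_Y\le\Ent\mu+\eta d\le2\eta d$. By Claim~\ref{cl.BL} and
rotation invariance,
\begin{equation}\label{eq.local}
\E\Ent\nu_n\le2(2M+1)\eta .
\end{equation}

The next claim resembles Sudakov's theorem on typical marginals
\cite{Su}. Here, however, only a two-parameter family of projections
is available.

\begin{claim}\label{cl.clt}
For every $\delta>0$ there are events $\Omega_n$, with
$\PP(\Omega_n)\ge1-\delta$ for large $n$, that have the following
property. Any sequence of measures $\nu_n(\omega_n)$, with
$\omega_n\in\Omega_n$ and $n\to\infty$, has a subsequence that
converges, weakly and with all moments, to a possibly degenerate
Gaussian measure.
\end{claim}

\begin{proof}
Put $\theta_j=\|\int\Pi_x^{\otimes j}\,d\sigma(x)\|$. Then
$\theta_1=(2M+1)/d$. The Schur test and Claim~\ref{cl.proj}(iii) give
\[
\theta_3\le\sup_x\int\|\Pi_x\Pi_y\|^3\,d\sigma(y)\lesssim M^3n^{-3/2}.
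\]

Fix $X$, and expand $G(Z)=m(tX+\sqrt t\,Z)$ into Wiener chaoses $G_k$.
Expand $\Pi_xG$ in Hermite polynomials of $\Pi_xZ$, with coefficients
depending on $Z-\Pi_xZ$, and let $R_xG$ be the sum of the terms of
degree at least $2$. The operator $R_x$ is an orthogonal projection
that preserves each chaos. The quantity $\E_Z\|R_xG_k\|^2$ is bounded
both by $\E_Z\|\Pi_xG_k\|^2$ and by
$\E_Z\|\Pi_x^{\otimes3}\nabla^2G_k\|^2$, where $\nabla^2G_k$ takes
values in $\HH_n^{\otimes3}$. Since
$\E_Z\|\nabla^2G_k\|^2=k(k-1)\E_Z\|G_k\|^2$, we get
\begin{align*}
\int\E_Z\|R_xG\|^2\,d\sigma(x)
&\le\sum_k\min(\theta_1,\theta_3k^2)\,\E_Z\|G_k\|^2\\
&\le\sqrt{\theta_1\theta_3}\,\sum_kk\,\E_Z\|G_k\|^2
=\sqrt{\theta_1\theta_3}\;\E_Z\|\nabla G\|_{\rm HS}^2 .
\end{align*}
Now average over $X$. The integrand on the left no longer depends on
$x$, and $\nabla G=\sqrt t\Cov(\mu_Y)$. So \eqref{eq.cov} gives
\begin{equation}\label{eq.affine}
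\E\|R_xG\|^2\lesssim M^2n^{-1/4}.
\end{equation}

For $z$ in the range of $\Pi_x$, put $H(z)=\Pi_xG(Z-\Pi_xZ+z)$. Let
$\ell$ be the best affine approximation to $H$ in $L^2(\gamma)$. Then
\eqref{eq.affine} says that
$\E\|H-\ell\|^2_{L^2(\gamma)}\lesssim M^2n^{-1/4}$. Also,
$\E\|\ell\|^2_{L^2(\gamma)}\le\E\|\Pi_xX\|^2=2M+1$. For a large
$B=B(M,\delta)$, let $\Omega_n$ be the event that
\[
\|H-\ell\|_{L^2(\gamma)}\le n^{-1/10},\qquad
\|\ell\|_{L^2(\gamma)}\le B,\qquad\|\Pi_xZ\|\le B .
\]

Let $\Lambda_n(u)=\log\int e^{\langle u,\zeta\rangle}\,d\nu_n(\zeta)$.
Tilting $\mu_Y$ by $e^{\langle u,\xi\rangle}$ produces $\mu_{Y+u}$.
Therefore
\[
\nabla\Lambda_n(u)=\Pi_xm(Y+u)=H(\Pi_xZ+u/\sqrt t\,).
\]
Given $\omega_n\in\Omega_n$, pass to a subsequence along which $\ell$,
$\Pi_xZ$ and $t$ converge. Then $\nabla\Lambda_n$ converges in
$L^2_{\rm loc}$ to an affine map. By the Poincar\'e inequality,
$\Lambda_n$ minus a suitable constant converges in $L^2_{\rm loc}$ to a
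polynomial of degree at most $2$. By convexity, the convergence is
locally uniform. Since $\Lambda_n(0)=0$, the constants converge too.
Thus the Laplace transforms of $\nu_n$ converge everywhere to that of a
Gaussian measure.
\end{proof}

\subsection{Proof of Lemma~\ref{lem.main}}

Let $q_n$ be the projection of $\psi_n$ onto the polynomials of degree
at most $2$. By \eqref{eq.moments},
$\E[q_n\mid A_n]=\E q_n=\E\psi_n$. Hence
\[
\Delta_{A_n}(\psi_n)=\E\int(\psi_n-q_n)\,d\nu_n .
\]
Consider
\[
W_n=\Big(\int(\psi_n-q_n)\,d\nu_n-C_2b\Ent\nu_n\Big)_+ .
\]
By Claim~\ref{cl.gauss}, $W_n\le C_2b$. We claim that
$\sup_{\Omega_n}W_n\to0$. Indeed, take any $\omega_n\in\Omega_n$ along
any subsequence. Along a further subsequence, $\psi_n\to\psi$ locally
uniformly with $b(\psi)\le b$, $q_n\to q$, and $\nu_n(\omega_n)$
converges with its moments to a Gaussian measure $\nu$. The integrals
in $W_n(\omega_n)$ converge to $\int(\psi-q)\,d\nu$, and entropy is
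lower semicontinuous. So the Gaussian case of Claim~\ref{cl.gauss}
gives $W_n(\omega_n)\to0$.

Since $\delta$ in Claim~\ref{cl.clt} is arbitrary, $\E W_n\to0$. The
lemma now follows from \eqref{eq.local}. \hfill$\Box$

\section{The variance}\label{sec.var}

Here we prove \eqref{eq.var}. By \eqref{eq.scales}, the scales
$s>c_0n$ contribute $O(n)$ to $N$. There are $O(\log n)$ other scales,
so it suffices to bound $\Var N_s(f)$ for each of them.

The function $N_s$ is even, so it has no odd chaoses. By rotation
invariance, its second chaos is a multiple of $\|f\|^2-(2n+1)$. This
multiple is zero, because $N_s(f)$ is independent of $\|f\|$. (For the
nodal length, the vanishing of the second chaos is the known
explanation of Berry's cancellation; see \cite{MRW}.)

Take $M=\max(M_s,\lceil6\log n\rceil)\le n$. For each $x$, form
$\psi_M$ from $F=\phi_s(\cdot,x)$, and let $g_x$ be the projection of
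$\psi_M(f)$ onto the chaoses of order at least $4$. By
Claim~\ref{cl.psi}(iii) and \eqref{eq.phi},
\[
\Big\|N_s-\E N_s-\int g_x\,dx\Big\|_2\lesssim1,\qquad
\|g_x\|_2\lesssim s^{-5/4}\log^Cn .
\]
Identify the $k$-th chaos of $g_x$ isometrically with a symmetric
tensor $T_x\in\HH_n^{\otimes k}$. Since $g_x$ depends only on
$\Pi_xf$, this tensor is fixed by $\Pi_x$ acting on any factor. So, for
$k\ge4$,
\[
\langle T_x,T_y\rangle=\big\langle T_x,\,
(\Pi_y\otimes\Pi_x\otimes\Pi_x\Pi_y\otimes\Pi_x\Pi_y\otimes I)\,T_y
\big\rangle .
\]
Write $\Pi^{(1)}$ for the action of $\Pi$ on the first factor. By the
symmetry of $T_y$, we get
\[
|\langle T_x,T_y\rangle|\le\tfrac12\|\Pi_x\Pi_y\|^2
\big(\|\Pi_y^{(1)}T_x\|^2+\|\Pi_x^{(1)}T_y\|^2\big).
\]
Integrating in $x$ and $y$ and summing over $k$, we obtain
\[
\Big\|\int g_x\,dx\Big\|_2^2\lesssim
n^2\sup_x\,\|g_x\|_2^2\,\Big\|\int\|\Pi_x\Pi_y\|^2\,\Pi_y\,dy\Big\| .
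\]
By Claims~\ref{cl.proj}(ii) and \ref{cl.mass},
$\|\int_{d_*(x,y)\le R}\Pi_y\,dy\|\lesssim MR$ for $R\ge M$. Splitting
the sphere into dyadic rings and using Claim~\ref{cl.proj}(iii), we
bound the last operator norm by $C\min(Mn,M^3)\log n$. Since
$M\lesssim s\log n$, this yields
\[
\Var N_s(f)\lesssim n^2\min(ns^{-3/2},s^{1/2})\log^Cn
\le n^{9/4}\log^Cn .
\]
This completes the proof of Theorem~\ref{thm.var}. \hfill$\Box$

\section{Sharpness: the lower bound in Theorem~\ref{thm.main}}
\label{sec.sharp}

By \cite[Section~6]{NS1}, $\PP\{N(f)<an^2/2\}\ge e^{-Cn}$ for large
$n$. So we may assume that $\e$ is smaller than a numerical constant.

Fix a small $\kappa>0$. Let $\vartheta$ be the latitude, let
$\mathcal B$ be the band $\{|\vartheta|<\kappa\}$, and let
$m=\lfloor n\cos\kappa\rfloor$. Write
$\sqrt n\,e_m=v_n(\vartheta)\cos m\varphi$. We use the classical
asymptotics of Legendre functions of large degree and order \cite{O}.
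As $n\to\infty$, we have $v_n\to0$ locally uniformly in
$\{|\vartheta|>\kappa\}$, and
\[
v_n(\vartheta)=\frac2{\sqrt\pi}\,
\frac{\cos\Phi_n(\vartheta)}{(\cos^2\vartheta-\cos^2\kappa)^{1/4}}
+o(1)
\]
locally uniformly in $\{|\vartheta|<\kappa\}$, where $\Phi_n'/n$
converges locally uniformly to a positive continuous function.

For a large constant $A$, put
\[
h=A\sqrt{\kappa n}\,e_m=u\cos m\varphi,\qquad g=f+h .
\]
Then $\|h\|^2=A^2\kappa n$. In $\mathcal B$, the function $u$
oscillates with amplitude at least $A$. Averaging over the phase, we
get, for large $n$,
\begin{equation}\label{eq.u1}
\int_{\mathcal B}e^{-cu^2}\lesssim\kappa n^2/A .
\end{equation}
Let the subscripts $1$ and $2$ denote derivatives in $n\varphi$ and
$n\vartheta$. We have $\int|\nabla h|^2=(1+1/n)\int h^2$, and the
derivative along the parallels accounts for at least $(m/n)^2\int h^2$
of this. So $\int u_2^2\lesssim A^2\kappa^3n^2$ for large $n$, and
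\begin{equation}\label{eq.u2}
\int_{\mathcal B}|u_2|\lesssim A\kappa^2n^2 .
\end{equation}

Each component of $Z(g)$ inside $\mathcal B$ has a northernmost point,
where $g=g_1=0$. At such a point, the Jacobian of $(g,g_1)$ has
absolute value $|g_2g_{11}|$. Its conditional mean is at most
$C(1+|u_2|)(1+|u|)$, since $f_2$ is independent of $(f,f_1)$. The
density of $(g,g_1)$ at the origin is at most $Ce^{-cu^2}$, since
$h^2+h_1^2\ge u^2/2$. By the Kac--Rice formula \cite[Chapter~6]{AW},
\eqref{eq.u1} and \eqref{eq.u2}, the mean number of components inside
$\mathcal B$ is at most
\[
C\int_{\mathcal B}(1+|u_2|)e^{-cu^2}
\lesssim\kappa n^2(A^{-1}+A\kappa).
\]

Now fix $S$ and consider $\sum_{s\le S}\int\E\phi_s(g,x)\,dx$. The
points within $5S$ of $\partial\mathcal B$ contribute $o(n^2)$. The
other points of $\mathcal B$ contribute at most the mean just
estimated. Near a point of fixed latitude $|\vartheta|>\kappa$, we have
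$\|h\|_{C^1(D(x,6S))}\to0$ by Claim~\ref{cl.basic}(i). So
$\E\phi_s(g,x)-\E\phi_s(f,x)\to0$ by Claims~\ref{cl.stab} and
\ref{cl.local}(iii). By bounded convergence, the complement of
$\mathcal B$ contributes at most $(1-\sin\kappa)\E N(f)+o(n^2)$. Using
\eqref{eq.scales} and letting $S\to\infty$, we get
\[
\limsup\frac{\E N(f+h)}{n^2}\le
a-a\sin\kappa+C\kappa(A^{-1}+A\kappa)\le a-\frac{a\kappa}2,
\]
provided that $A$ is a large numerical constant and $\kappa$ is small.

Take $\kappa=5\e/a$, and let $\mathcal E=\{N<(a-\e)n^2\}$. For large
$n$ we have $\E N(f+h)\le(a-2\e)n^2$, so Markov's inequality gives
$\PP\{f+h\in\mathcal E\}\ge\e/a$. By the Cameron--Martin formula and
the Cauchy--Schwarz inequality,
\[
\PP\{f\in\mathcal E\}\ge\PP\{f+h\in\mathcal E\}^2\,e^{-\|h\|^2}
\ge(\e/a)^2e^{-5A^2\e n/a}.
\]
This is at least $e^{-C\e n}$ for $n\ge n_0(\e)$. \hfill$\Box$

\end{document}
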